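\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\RG}{R\Gamma}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\tZ}{\widetilde{Z}}

\begin{document}

\title[Degeneration is not a derived invariant]{Hodge-to-de Rham and Hochschild--Kostant--Rosenberg degeneration are not derived invariants}
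\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we construct two derived equivalent smooth projective varieties in characteristic $p$ such that the Hodge-to-de Rham spectral sequence degenerates for exactly one of them. We do the same for the Hochschild--Kostant--Rosenberg spectral sequence. In particular, the sum of all Hodge numbers is not a derived invariant.

The main step is the construction of an abelian variety with an action of $(\ZZ/p)^2$ whose cohomology complex is equivariantly formal, while that of its dual is not.

We also obtain derived equivalent complex projective varieties whose total integral cohomology groups are not isomorphic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Since Mukai's work on abelian varieties, much effort has gone into deciding how much of the cohomology of a smooth projective variety $X$ is determined by its derived category $D^b(X)$ \cite{Orlov} \cite{PS} \cite{AB}. The basic link between the two is Hochschild homology, which depends only on $D^b(X)$. It is related to Hodge and de Rham cohomology by the Hochschild--Kostant--Rosenberg (HKR) and the Hodge-to-de Rham spectral sequences
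$$ H^j(X,\Omega^i_X) \Rightarrow HH_{i-j}(X)\,, \qquad H^j(X,\Omega^i_X) \Rightarrow H^{i+j}_{\dR}(X)\,.$$
Both degenerate in characteristic zero. In characteristic $p$, the first one degenerates when $\dim X\leq p$ \cite{Yekutieli} \cite{AV}, and so does the second one if $X$ also lifts modulo $p^2$ \cite{DI}. In higher dimension both statements fail, by work of Antieau--Bhatt--Mathew \cite{ABM} and of Petrov \cite{Petrov}.

One is thus led to ask whether degeneration passes from a variety to its Fourier--Mukai partners. The known results are positive and concern dimensions at most $p$. In that range the sums $\sum_j h^{j,j-i}$ are derived invariants. Antieau and Bragg \cite[2.6]{AB} proved Hodge-to-de Rham degeneration for every partner of a variety which lifts modulo $p^2$, and Moore \cite{Moore} showed that the hypotheses of the Deligne--Illusie theorem are themselves derived invariant. Individual Hodge numbers can change under derived equivalence, as shown by Addington--Bragg and Petrov \cite{AddB}. To our knowledge, the question of degeneration has remained open for both spectral sequences.

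The purpose of this article is to answer it negatively, for both of them and in every positive characteristic. Let $k$ be an algebraically closed field of characteristic $p>0$.

\begin{theorem}[see theorem~\ref{HdR}]\label{M1}
In every dimension $n\geq 4p-2$ there are smooth projective varieties $X$ and $Y$ over $k$, with a $k$-linear exact equivalence $D^b(X)\simeq D^b(Y)$, such that the Hodge-to-de Rham spectral sequence degenerates for $X$ but not for $Y$.
\end{theorem}

\begin{theorem}[see theorem~\ref{HKR}]\label{M2}
In every dimension $n\geq 3p-1$ there are smooth projective varieties $X$ and $Y$ over $k$, with a $k$-linear exact equivalence $D^b(X)\simeq D^b(Y)$, such that the HKR spectral sequence degenerates for $Y$ but not for $X$. In particular
$$\sum_{i,j} h^{i,j}(X) > \sum_{i,j} h^{i,j}(Y)\,.$$
\end{theorem}

In both theorems the varieties and the equivalence lift to the ring of Witt vectors $W(k)$. Any pair as in theorem~\ref{M2} has dimension greater than $p$, so the bound there is optimal up to a factor of three.

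Our varieties are dual isotrivial abelian schemes, as in Petrov's appendix to \cite{AddB}. Their fibres are $A=E\otimes I$ and $B=E\otimes I^{\vee}$, where $E$ is an elliptic curve and $I$ is the root lattice of $SL_{2p}$, with an action of $G=(\ZZ/p)^2$. It is known that the cohomology complex of a torus or of an abelian variety need not split equivariantly \cite{CV} \cite{Totaro} \cite{Petrov}. We take from Petrov \cite{Petrov} the idea that the obstruction is governed by Frobenius, so that for supersingular $E$ it is seen by de Rham cohomology and not by coherent cohomology. The new point is that the obstruction is not preserved by duality: it vanishes for $A$ (proposition~\ref{formal}) and does not vanish for $B$ (theorem~\ref{nonformal}). The Fourier--Mukai transform does not distinguish the two.

The same construction applies over the complex numbers. There it is known that a derived equivalence can move torsion from one cohomological degree to another \cite{Addington}. We show that the torsion changes even if the degrees are ignored.

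\begin{theorem}[see theorem~\ref{complex}]\label{M3}
For every prime $p$ there are derived equivalent smooth complex projective varieties $X$ and $Y$ of dimension $4p-2$, with the same Betti numbers, such that
$$\sum_i \dim H^i(X,\FF_p) > \sum_i \dim H^i(Y,\FF_p)\,.$$
\end{theorem}

All these are torsion phenomena. The abelian schemes $X$ and $Y$ are isogenous, and they do not contradict Orlov's conjecture \cite{Orlov} on rational motives.

\section{Preliminaries}
We fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. A {\em variety} is smooth, projective and connected. It is defined over $k$, except when we consider singular cohomology. In that case it is defined over $\CC$ and $k$ is the field of coefficients.

\begin{notation}
For a variety $U$ over $k$ with diagonal $\Delta$, let $\cH_U=L\Delta^{\ast}\Delta_{\ast}\cO_U$. Its $i$th homology sheaf is $\Omega^i_U$ and $HH_n(U)=H^{-n}(U,\cH_U)$. The HKR spectral sequence is the one attached to the canonical filtration of $\cH_U$. We write
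$$ h(U)=\sum_{i,j}\dim H^j(U,\Omega^i_U)\,,\quad b_{\dR}(U)=\sum_n \dim H^n_{\dR}(U)\,,$$
$$ hh(U)=\sum_n\dim HH_n(U)\,.$$
\end{notation}

\begin{remark}\label{numerical}
The Hodge-to-de Rham spectral sequence degenerates if and only if $b_{\dR}(U)=h(U)$, and the HKR spectral sequence degenerates if and only if $hh(U)=h(U)$. The number $hh(U)$ is a derived invariant, see \cite[\S2]{AB}. All three numbers are doubled when $U$ is replaced by $U\times\PP^1$. Hence it suffices to prove theorems~\ref{M1} and~\ref{M2} in the lowest dimension stated.
\end{remark}

\begin{definition}
Let $G$ be a finite $p$-group. A {\em $G$-complex} is an object $C$ of the derived category of $kG$-modules whose total cohomology $H^{\ast}(C)$ is finite-dimensional. It is {\em formal} if it is isomorphic in this category to $\bigoplus_i H^i(C)[-i]$. A complex of coherent sheaves is called formal under the same condition.
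\end{definition}
We write $H^n(G;C)$ for hypercohomology and $H^n(G)$ for $H^n(G;k)$. Tensor products of $G$-complexes are taken over $k$. We will often use that every one-dimensional $kG$-module is trivial.

\begin{notation}\label{theories}
A {\em theory} $R$ is one of the three functors
$$R_{\cO}(U)=\RG(U,\cO_U)\,,\quad R_{\dR}(U)=\RG_{\dR}(U/k)\,,\quad R_{\sing}(U)=C^{\ast}(U(\CC);k)\,.$$
Each takes values in $E_{\infty}$-algebras over $k$ and satisfies the K\"unneth formula and descent along finite \'etale covers. Moreover $R(U)$ is represented by a cosimplicial commutative $k$-algebra. For $R_{\dR}$, this is seen by computing it as the cohomology of the structure sheaf on the crystalline site of $U/k$. We denote by $\varphi$ the map induced on cohomology by the $p$th power map of this algebra.
\end{notation}

\begin{remark}\label{frob}
Let $E$ be an elliptic curve. The map $\varphi$ is non-zero on $H^1(R(E))$ in each of the following cases:
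\begin{itemize}
\item[-] $R=R_{\sing}$, since $\varphi$ fixes the classes with coefficients in $\FF_p$;
\item[-] $R=R_{\cO}$ and $E$ is ordinary;
\item[-] $R=R_{\dR}$ and $E$ is arbitrary, since $\varphi$ is then the surjection $H^1_{\dR}(E)\to H^1(E,\cO_E)$ followed by the $p$-linear injection $H^1(E,\cO_E)\to H^1_{\dR}(E)$ of the conjugate filtration.
\end{itemize}
\end{remark}

We will use the following three results. The first one says that the Steenrod operation $P^0$ of a cosimplicial commutative algebra is its Frobenius.

\begin{proposition}[{\cite{Priddy}, see also \cite[\S1.2]{Petrov}}]\label{steenrod}
Let $M$ be a cosimplicial commutative $k$-algebra and $x\in H^1(M)$. Let the cyclic group $C_p$ permute the factors of $M^{\otimes p}$ and act trivially on $M$. The equivariant composite
$$ k[-p]\simeq k[-1]^{\otimes p}\xrightarrow{x^{\otimes p}} M^{\otimes p}\longrightarrow M$$
is a class in $H^p(C_p;M)=\bigoplus_i H^{p-i}(C_p)\otimes H^i(M)$. Its component with $i=1$ is $\kappa\otimes\varphi(x)$, for a non-zero class $\kappa\in H^{p-1}(C_p)$.
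\end{proposition}

\begin{proposition}[{\cite[1.1]{Mukai}}]\label{mukai}
Let $X$ and $Y$ be dual abelian schemes over a variety $Z$. The Poincar\'e bundle on $X\times_Z Y$ is the kernel of an equivalence $D^b(X)\simeq D^b(Y)$.
\end{proposition}

\begin{proposition}[{\cite[1.5]{Deligne}}]\label{deligne}
Let $U$ be a smooth complete intersection of dimension $d$ in a projective space over $k$, and let $\eta\in H^1(U,\Omega^1_U)$ be the hyperplane class. Suppose $i+j<d$. Then $H^j(U,\Omega^i_U)$ is zero if $i\neq j$, and has basis $\eta^i$ if $i=j$.
\end{proposition}

\section{Cohomology of Godeaux--Serre varieties}\label{base}
In this section we describe the base of our abelian schemes. Let $G$ be an abelian $p$-group and $d\geq 2$. By \cite[Proposition 15]{Serre} there are, over $k$ as well as over $\CC$, a linear representation $V$ of $G$ and a $G$-stable smooth complete intersection $\tZ\subset\PP(V)$ of dimension $d$ on which $G$ acts freely. We put $Z=\tZ/G$.

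\begin{remark}\label{lift}
In Serre's construction one may take for $V$ a large multiple of the regular representation, and $\tZ$ is cut out by invariant forms. We make this choice. The invariant forms are then spanned by orbit sums of monomials, so over $k$ they lift to invariant forms over $W(k)$. The lifted equations define a smooth projective $W(k)$-scheme with a free $G$-action and with special fibre $\tZ$.
\end{remark}

\begin{notation}
Let $D$ be one of the $G$-complexes $R(\tZ)$ or $\RG(\tZ,\Omega^i)$, or the sum
$$D_{\Hdg}=\bigoplus_i\RG(\tZ,\Omega^i_{\tZ})[-i]\,.$$
For a $G$-complex $C$ we set
$$ w_D(C)=\sum_n\dim H^n(G;C\otimes D)\,.$$
We abbreviate this to $w_{\Hdg}$, $w_{\dR}$ or $w_{\sing}$ when $D$ is $D_{\Hdg}$, $R_{\dR}(\tZ)$ or $R_{\sing}(\tZ)$.
\end{notation}
A finite-dimensional $kG$-module $Q$ defines a flat bundle, or a local system, on $Z$. By descent, $H^{\ast}(G;Q\otimes D)$ is the corresponding cohomology of $Z$ with these coefficients. In particular $w_D(Q)$ is finite. The function $w_D$ is additive and invariant under shifts.

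\begin{lemma}\label{count}
We have $w_D(C)\leq w_D(H^{\ast}(C))$. The inequality is strict if, for some $b$ and $n$, the connecting homomorphism
$$ H^n(G;H^b(C)[-b]\otimes D)\longrightarrow H^{n+1}(G;\tau_{<b}C\otimes D)$$
is non-zero.
\end{lemma}
\begin{proof}
The triangle $\tau_{<b}C\to\tau_{\leq b}C\to H^b(C)[-b]$ gives
$$w_D(\tau_{\leq b}C)\leq w_D(\tau_{<b}C)+w_D(H^b(C))\,,$$
with equality if and only if all its connecting homomorphisms vanish. Now add these inequalities over all $b$.
\end{proof}

\begin{lemma}\label{inject}
Let $R$ be a theory and $K$ a $G$-complex with cohomology in degrees $\geq 0$. The unit $k\to R(\tZ)$ induces an injection
$$H^d(G;K)\longrightarrow H^d(G;K\otimes R(\tZ))\,.$$
\end{lemma}
\begin{proof}
Suppose first that $R$ is $R_{\cO}$ or $R_{\sing}$. The group $G$ fixes a point of $\PP(V)$, so the unit $k\to R(\PP(V))$ has an equivariant retraction. The cone $M$ of $R(\PP(V))\to R(\tZ)$ has cohomology in degrees $\geq d$, by proposition~\ref{deligne} or by the Lefschetz hyperplane theorem. Hence $H^{d-1}(G;K\otimes M)=0$, which gives the claim. The case of $R_{\dR}$ follows, because the unit of $R_{\cO}(\tZ)$ factors through that of $R_{\dR}(\tZ)$.
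\end{proof}

\begin{lemma}\label{basedeg}
For every finite-dimensional $kG$-module $Q$ we have $w_{\dR}(Q)=w_{\Hdg}(Q)$.
\end{lemma}
\begin{proof}
Let $h^m(Q)$ and $b^m(Q)$ be the dimensions of the Hodge and de Rham cohomology of $Z$ in total degree $m$, with coefficients in the flat bundle defined by $Q$.

The line bundle $\cO(1)$ is $G$-linearized, so it descends to $Z$. Let $\eta\in H^1(Z,\Omega^1_Z)$ be its Chern class. By proposition~\ref{deligne}, the powers of $\eta$ define a morphism of $G$-complexes $\bigoplus_{i=0}^d k[-2i]\to D_{\Hdg}$ which is an isomorphism on cohomology in degrees $<d$. So for $m<d$, every class in $H^m(G;Q\otimes D_{\Hdg})$ is a sum of products $c\,\eta^i$ with $c\in H^{\ast}(G;Q)$. Both $c$ and $\eta$ are permanent cycles for the Hodge-to-de Rham spectral sequence, and therefore so are these products. Hence no non-zero differential starts in total degree $<d$, and $h^m(Q)=b^m(Q)$ for $m<d$.

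Serre duality and Poincar\'e duality give $h^m(Q)=h^{2d-m}(Q^{\vee})$ and $b^m(Q)=b^{2d-m}(Q^{\vee})$, so the equality also holds for $m>d$. Since the two Euler characteristics agree, it holds for $m=d$.
\end{proof}

\section{A pair of dual abelian varieties}\label{fibre}
In this section we describe the fibres of our abelian schemes and compare their cohomology complexes.

\begin{notation}
From now on $G=G_1\times G_2$, where $G_1$ and $G_2$ are cyclic of order $p$. Let $S=S_1\amalg S_2$, where $G_j$ acts simply transitively on $S_j$ and trivially on the other subset. Let $L=\ZZ^S$, with basis $(e_s)_{s\in S}$, and let $\sigma=\sum_s e_s$. We consider the dual $G$-lattices
$$ I=\ker(\mathrm{sum}:L\to\ZZ)\,,\qquad I^{\vee}=L/\ZZ\sigma\,,$$
of rank $g=2p-1$. A subscript $k$ denotes extension of scalars to $k$, and we put $\Lambda=\bigoplus_i\bigwedge^iI_k$.
\end{notation}
Since $\bigwedge^gI_k$ is a trivial module, we have
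\begin{equation}\label{selfdual}
\textstyle\bigwedge^iI_k^{\vee}\simeq\bigwedge^{g-i}I_k\,,\qquad\text{and so}\qquad\bigoplus_i\bigwedge^iI_k^{\vee}\simeq\Lambda\,.
\end{equation}

\begin{definition}
For an elliptic curve $E$, let
$$ A=E\otimes I=\ker(\mathrm{sum}:E^S\to E)\,,\qquad B=E\otimes I^{\vee}=E^S/E\,.$$
\end{definition}
These are abelian varieties of dimension $g$ on which $G$ acts by group automorphisms. The principal polarization of $E$ identifies $B$ equivariantly with the dual of $A$.

When a theory $R$ is understood, we write $H^{\ast}(U)$ for the cohomology of $R(U)$ and $H$ for $H^1(E)$. Then
$$\textstyle H^{\ast}(A)=\bigwedge^{\ast}(I^{\vee}\otimes H)\,,\quad H^{\ast}(B)=\bigwedge^{\ast}(I\otimes H)\subset\bigwedge^{\ast}(L\otimes H)=H^{\ast}(E^S)\,.$$

\begin{remark}\label{same}
By (\ref{selfdual}), the ungraded $kG$-modules $H^{\ast}(A)$ and $H^{\ast}(B)$ are isomorphic. Both are $\Lambda$ for the theory $R_{\cO}$, and both are $\Lambda\otimes\Lambda$ for $R_{\dR}$ and $R_{\sing}$.
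\end{remark}

\subsection{Formality}
We begin with the real torus $T=(I\otimes\RR)/I$. It is the Jacobian of the graph with two vertices joined by the set of edges $S$. The next lemma is an analogue, for this graph, of the degeneration theorem for Jacobians of curves in \cite{PSk}.

\begin{lemma}\label{torus}
The $G$-complex $C^{\ast}(T;k)$ is formal.
\end{lemma}
\begin{proof}
Let $N_{\ast}$ be the complex of normalized singular chains of $T$ with coefficients in $k$. As $T$ is a topological abelian group, the shuffle product makes $N_{\ast}$ a differential graded algebra, on which $G$ acts by automorphisms. The square of a $1$-chain $\gamma$ is $\pm(s_0\gamma\cdot s_1\gamma-s_1\gamma\cdot s_0\gamma)$, computed in the group ring of the abelian group of singular $2$-simplices. It is therefore zero.

For $s\in S$, consider the path
$$\gamma_s:[0,1]\longrightarrow T\,,\qquad t\longmapsto t\,\bigl(e_s-\tfrac{1}{2p}\sigma\bigr)\,.$$
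The group $G$ permutes these paths. They all start at $0$, and they have a common end point because $e_s-e_{s'}\in I$. So $e_s\mapsto\gamma_s$ restricts to an equivariant map from $I_k$ to the $1$-cycles of $N_{\ast}$, which induces the canonical isomorphism $I_k\simeq H_1(T;k)$. This map extends to an equivariant morphism of differential graded algebras $(\bigwedge^{\ast}I_k,0)\to N_{\ast}$. The latter is a quasi-isomorphism, since the Pontryagin algebra of $T$ is the exterior algebra on $H_1(T;k)$. Dualizing gives the lemma.
\end{proof}

\begin{proposition}\label{formal}
The following $G$-complexes are formal:
\begin{itemize}
\item[a)] $R_{\sing}(A)$, for a complex elliptic curve $E$;
\item[b)] $R_{\cO}(A)$ and $R_{\dR}(A)$, for an ordinary elliptic curve $E$;
\item[c)] $R_{\cO}(A)$ and $R_{\cO}(B)$, for a supersingular elliptic curve $E$.
\end{itemize}
\end{proposition}
\begin{proof}
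a) The $G$-space $A(\CC)$ is $T\times T$, so lemma~\ref{torus} applies.

b) The maximal pro-$p$ quotient of $\pi_1(A,0)$ is $\ZZ_p\otimes I$. Since $G$ fixes the origins of $A$ and $T$, we have equivariant multiplicative maps
$$ C^{\ast}(T;\FF_p)\longleftarrow\RG_{\mathrm{cont}}(\ZZ_p\otimes I,\FF_p)\longrightarrow\RG_{\text{\'et}}(A,\FF_p)$$
and $\RG_{\text{\'et}}(A,\FF_p)\otimes k\to R_{\cO}(A)$. To see that they are quasi-isomorphisms, we forget the action and use the K\"unneth formula to replace $I$ by $\ZZ$. In that case the claim follows from the Artin--Schreier sequence, because $E$ is ordinary. So $R_{\cO}(A)$ is formal by lemma~\ref{torus}.

Let $\omega=H^0(A,\Omega^1_A)$. Then $\Omega^i_A=\cO_A\otimes\bigwedge^i\omega$, and the elements of $\bigwedge^i\omega$ are closed. We obtain an equivariant map of complexes of \'etale sheaves $\bigoplus_i\bigwedge^i\omega\,[-i]\to\Omega^{\bullet}_A$, whose source consists of constant sheaves. By the previous paragraph it induces an isomorphism on the cohomology of each term. Thus $R_{\dR}(A)\simeq\bigoplus_iR_{\cO}(A)\otimes\bigwedge^i\omega\,[-i]$, which is formal.

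c) The ring $\mathrm{End}(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. It acts on the line $H^1(E,\cO_E)$ through its residue field $\FF_{p^2}$ at $p$. Choose $\alpha\in\mathrm{End}(E)$ acting by a generator $\zeta$ of $\FF_{p^2}^{\times}$.

Let $F$ be $A$ or $B$. The origin gives an equivariant splitting $R_{\cO}(F)=k\oplus C$, where $C$ has cohomology in degrees $1,\ldots,g$. The endomorphism $\alpha\otimes 1$ of $F$ commutes with $G$, so it defines an endomorphism of the $G$-complex $C$, which acts on $H^i(C)$ by $\zeta^i$. The scalars $\zeta,\ldots,\zeta^g$ are distinct because $g=2p-1\leq p^2-1$. The algebra $\mathrm{End}(C)$ is finite-dimensional and its idempotents split, so $C$ is the direct sum of its generalized eigenspaces. Each of them has cohomology in at most one degree.
\end{proof}

\subsection{Non-formality}
For $B$ the situation is the opposite, as soon as Frobenius is non-zero.

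\begin{theorem}\label{nonformal}
Let $R$ be a theory and $E$ an elliptic curve such that $\varphi$ is non-zero on $H=H^1(E)$. Then there is a class $a\in H^{p-1}(G;H^p(B))$ which is not in the image of
$$ H^{2p-1}(G;\tau_{\leq p}R(B))\longrightarrow H^{p-1}(G;H^p(B))\,.$$
In particular, the morphism of $G$-complexes $\tau_{\leq p}R(B)\to H^p(B)[-p]$ has no section.
\end{theorem}

\begin{remark}
Over $\CC$ the asymmetry is visible on fixed loci: $A^G\simeq E\times E[p]$ has $p^2$ components, whereas $B^G\simeq E$ is connected. We will not use this.
\end{remark}

\subsection{Proof of theorem~\ref{nonformal}}
We regard $H^{\ast}(G_1)$ and $H^{\ast}(G_2)$ as subalgebras of $H^{\ast}(G)=H^{\ast}(G_1)\otimes H^{\ast}(G_2)$. Let $u_j$ be a generator of $H^2(G_j)$. Then $u_1u_2$ is not a zero divisor in $H^{\ast}(G)$. Let $f_j\in\bigwedge^pL_k$ be the wedge product, in some order, of the $e_s$ with $s\in S_j$. It is a $G$-invariant vector.

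\begin{lemma}\label{koszul}
There are non-zero classes $\epsilon_j\in H^{p-1}(G_j)$ such that
$$\textstyle\epsilon_1f_1-\epsilon_2f_2\in H^{p-1}(G;\bigwedge^pL_k)$$
is the image of a class $a_0\in H^{p-1}(G;\bigwedge^pI_k)$.
\end{lemma}
\begin{proof}
Let $\iota$ be contraction with the functional $\mathrm{sum}:L_k\to k$. The Koszul complex $(\bigwedge^{\ast}L_k,\iota)$ is exact, and its cycles in degree $i$ are $\bigwedge^iI_k$. Let $\theta\in H^{p-1}(G;\bigwedge^{p-1}I_k)$ be the class of the extension
$$\textstyle 0\to\bigwedge^{p-1}I_k\to\bigwedge^{p-1}L_k\to\cdots\to\bigwedge^1L_k\to k\to 0\,.$$
Put $L_j=k^{S_j}$, and let $\epsilon_j\in H^{p-1}(G_j)$ be the class of its Koszul complex
$$\textstyle 0\to kf_j\to\bigwedge^{p-1}L_j\to\cdots\to\bigwedge^1L_j\to k\to 0\,.$$
The middle terms are free $kG_j$-modules, because $G_j$ permutes the non-empty proper subsets of $S_j$ freely. So $\epsilon_j$ is the image of $1$ under a dimension shifting isomorphism $\widehat{H}^0(G_j)\simeq H^{p-1}(G_j)$, and it is non-zero.

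The inclusion $L_j\subset L_k$ maps the second extension to the first one, by $f_j\mapsto\iota(f_j)$ on the left and by the identity on the right. Hence $\epsilon_j\,\iota(f_j)=\theta$ for $j=1,2$, and $\iota$ sends $\epsilon_1f_1-\epsilon_2f_2$ to zero in $H^{p-1}(G;\bigwedge^{p-1}I_k)$. The exact sequence
$$\textstyle 0\to\bigwedge^pI_k\to\bigwedge^pL_k\xrightarrow{\ \iota\ }\bigwedge^{p-1}I_k\to 0$$
now provides $a_0$.
\end{proof}

\begin{lemma}\label{induced}
For $0<b<p$, the class $u_1u_2$ annihilates $H^{\ast}(G;H^b(E^S))$.
\end{lemma}
\begin{proof}
The module $H^b(E^S)$ is the direct sum of the spaces $\bigotimes_sH^{m(s)}(E)$, indexed by the functions $m:S\to\ZZ_{\geq 0}$ with sum $b$, and $G$ permutes these summands. Such a function is non-zero on some $S_j$, and it is not constant there because $b<p$. So its stabilizer is contained in the other factor of $G$. Therefore $H^b(E^S)$ is a sum of modules induced from subgroups of $G_1$ or of $G_2$. The class $u_1u_2$ restricts to zero on these subgroups, and we conclude by Shapiro's lemma.
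\end{proof}

Choose $x\in H$ with $\varphi(x)\neq 0$. The map $v\mapsto v\otimes x$ induces equivariant maps $\bigwedge^pI_k\to H^p(B)$ and $\bigwedge^pL_k\to H^p(E^S)$. Let $a$ be the image of $a_0$ under the first, and $x_j$ the image of $f_j$ under the second. Up to sign, $x_j$ is the tensor product of copies of $x$ in the positions $s\in S_j$ and copies of $1$ elsewhere. We show that $a$ has the required property.

Fix an isomorphism $R(E)\simeq\bigoplus_iH^i(E)[-i]$ in the derived category of $k$, inducing the identity on cohomology. Its tensor power, combined with the K\"unneth formula, is an isomorphism of $G$-complexes
\begin{equation}\label{kunneth}
R(E^S)\simeq R(E)^{\otimes S}\simeq\bigoplus_bH^b(E^S)[-b]\,.
\end{equation}
Let $q:E^S\to B$ be the quotient map and $\delta:E\to E^S$ the diagonal. Both are equivariant, with $G$ acting trivially on $E$. Let $\lambda$ be the composite
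$$\lambda:R(E^S)\xrightarrow{\ \delta^{\ast}\ }R(E)\longrightarrow H[-1]\,.$$
It induces an $H^{\ast}(G)$-linear map from $H^{\ast}(G;R(E^S))$ to $H^{\ast-1}(G)\otimes H$. The morphism $q\delta$ factors through the origin of $B$, so $\lambda q^{\ast}=0$.

Suppose that $a$ lifts to $\widetilde{a}\in H^{2p-1}(G;\tau_{\leq p}R(B))$. Using (\ref{kunneth}), write
$$q^{\ast}\widetilde{a}=c_0+\cdots+c_p\,,\qquad c_b\in H^{2p-1-b}(G;H^b(E^S))\,.$$
Here $c_p=q^{\ast}a=\epsilon_1x_1-\epsilon_2x_2$. We apply $\lambda$ to each term.
\begin{itemize}
\item[-] We have $\lambda(c_0)=0$, since $\delta^{\ast}$ restricts on the summand $H^0(E^S)$ to the unit of $R(E)$.
\item[-] For $0<b<p$ we have $u_1u_2\,\lambda(c_b)=0$ by lemma~\ref{induced}, and so $\lambda(c_b)=0$.
\item[-] Under (\ref{kunneth}), the invariant vector $x_j$ corresponds up to sign to the morphism $k[-1]^{\otimes S_j}\to R(E)^{\otimes S}$ given by $x$ on the factors in $S_j$ and by the unit on the others. Since $\delta^{\ast}$ is the multiplication of $R(E)$, proposition~\ref{steenrod} gives $\lambda(x_j)=\kappa_j\otimes\varphi(x)$ with $0\neq\kappa_j\in H^{p-1}(G_j)$.
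\end{itemize}
Consequently
$$0=\lambda q^{\ast}\widetilde{a}=(\epsilon_1\kappa_1-\epsilon_2\kappa_2)\otimes\varphi(x)\,.$$
On the other hand, $\epsilon_j\kappa_j$ is a non-zero element of $H^{2p-2}(G_j)$. Indeed, for odd $p$ both factors are non-zero multiples of $u_j^{(p-1)/2}$, and for $p=2$ the algebra $H^{\ast}(G_j)$ is a polynomial ring. The two products lie in different K\"unneth summands of $H^{2p-2}(G)$, so their difference is non-zero. As $\varphi(x)\neq 0$, we have reached a contradiction, and theorem~\ref{nonformal} follows.\qed

\section{The Fourier--Mukai partners}\label{partners}
We now combine the base of section~\ref{base} with the fibres of section~\ref{fibre}.

\begin{definition}\label{XY}
Given an elliptic curve $E$ and an integer $d\geq 2$, let
$$X=(A\times\tZ)/G\,,\qquad Y=(B\times\tZ)/G\,.$$
\end{definition}
These are varieties of dimension $2p-1+d$. They are dual abelian schemes over $Z$, so $D^b(X)\simeq D^b(Y)$ by proposition~\ref{mukai}. Over $k$, remark~\ref{lift} and a lift of $E$ show that they lift to $W(k)$ as dual abelian schemes, together with their Poincar\'e bundle.

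\begin{notation}
Over $k$, we set $N=w_{\Hdg}(\Lambda\otimes\Lambda)$. By lemma~\ref{basedeg} we also have $N=w_{\dR}(\Lambda\otimes\Lambda)$.
\end{notation}

\begin{lemma}\label{formulas}
Let $F$ be $A$ or $B$, defined over $k$, and let $U=(F\times\tZ)/G$. Then
$$b_{\dR}(U)=w_{\dR}(R_{\dR}(F))\,,\qquad h(U)=w_{\Hdg}(R_{\cO}(F)\otimes\Lambda)\,.$$
\end{lemma}
\begin{proof}
Both formulas follow from descent along $F\times\tZ\to U$ and the K\"unneth formula. For the second one, note that $\Omega^i_F=\cO_F\otimes\bigwedge^i\omega$ equivariantly, where $\omega=H^0(F,\Omega^1_F)$ is isomorphic to $I_k^{\vee}$ or to $I_k$. In both cases $\bigoplus_i\bigwedge^i\omega\simeq\Lambda$, by (\ref{selfdual}).
\end{proof}

The next result shows that the obstruction of theorem~\ref{nonformal} survives on $Z$.

\begin{proposition}\label{drop}
Let $R$ and $E$ be as in theorem~\ref{nonformal}, and let $D=R(\tZ)$.
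\begin{itemize}
\item[a)] If $d=2p-1$, then $w_D(R(B))<w_D(H^{\ast}(B))$.
\item[b)] If $d=p$ and $Q=H^p(B)^{\vee}$, then $w_D(R(B)\otimes Q)<w_D(H^{\ast}(B)\otimes Q)$.
\end{itemize}
\end{proposition}
\begin{proof}
The origin gives an equivariant splitting $R(B)=k\oplus C$, where $C$ has cohomology in degrees $\geq 1$. It is enough to prove the inequalities for $C$. The $G$-complex $K=(\tau_{<p}C)[1]$ has cohomology in degrees $\geq 0$ and fits into a triangle
$$\tau_{\leq p}C\longrightarrow H^p(B)[-p]\xrightarrow{\ \partial\ }K\,.$$

a) By theorem~\ref{nonformal}, the class $\partial a\in H^{2p-1}(G;K)$ is non-zero. By lemma~\ref{inject}, so is its image in $H^{2p-1}(G;K\otimes D)$. This image is the value of the connecting homomorphism on $a\otimes 1$, and lemma~\ref{count} applies.

b) By the last assertion of theorem~\ref{nonformal}, the morphism $\partial$ is non-zero. Equivalently, $\partial\otimes Q$ sends the identity element of $H^0(G;H^p(B)\otimes Q)$ to a non-zero class in $H^p(G;K\otimes Q)$. We conclude as before, applying lemma~\ref{inject} to $K\otimes Q$ and lemma~\ref{count} to $C\otimes Q$.
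\end{proof}

\section{Hodge-to-de Rham degeneration}
In this section $E$ is supersingular and $d=2p-1$, so that $X$ and $Y$ have dimension $4p-2$.

\begin{theorem}\label{HdR}
We have
$$ b_{\dR}(Y)<h(Y)=h(X)=b_{\dR}(X)\,.$$
Thus the Hodge-to-de Rham spectral sequence degenerates for $X$ and does not degenerate for $Y$.
\end{theorem}
\begin{proof}
By proposition~\ref{formal}~c), remark~\ref{same} and lemma~\ref{formulas}, we have $h(X)=h(Y)=N$. By remark~\ref{frob}, proposition~\ref{drop}~a) applies to the theory $R_{\dR}$. It gives
$$b_{\dR}(Y)=w_{\dR}(R_{\dR}(B))<w_{\dR}(\Lambda\otimes\Lambda)=N\,.$$

Since $b_{\dR}(X)\leq h(X)$, it remains to show that $b_{\dR}(X)\geq N$. Choose a family $(E_t)$ of elliptic curves over a connected smooth curve, with non-constant $j$-invariant and with $E$ as one of its fibres. All but finitely many $E_t$ are ordinary. Keeping $\tZ$ fixed, we obtain a smooth projective family $X_t=((E_t\otimes I)\times\tZ)/G$. When $E_t$ is ordinary, proposition~\ref{formal}~b), remark~\ref{same} and lemma~\ref{formulas} give $b_{\dR}(X_t)=N$. The relative de Rham cohomology of this family is a perfect complex whose formation commutes with base change. So $t\mapsto b_{\dR}(X_t)$ is upper semicontinuous, and $b_{\dR}(X)\geq N$.
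\end{proof}

Theorem~\ref{M1} follows by remark~\ref{numerical}.

\begin{corollary}
The $W(k)$-modules $\bigoplus_iH^i_{\mathrm{crys}}(X/W(k))$ and $\bigoplus_iH^i_{\mathrm{crys}}(Y/W(k))$ are not isomorphic. So total crystalline cohomology is not a derived invariant.
\end{corollary}
\begin{proof}
By the universal coefficient theorem, $b_{\dR}$ is the rank of this module plus twice the number of its cyclic torsion summands.
\end{proof}

\begin{remark}
The variety $Y$ lifts to $W(k)$ and its Hodge-to-de Rham spectral sequence does not degenerate. The first such varieties were found by Petrov \cite{Petrov}, in the optimal dimension $p+1$.
\end{remark}

\section{HKR degeneration}
In this section $E$ is ordinary and $d=p$, so that $X$ and $Y$ have dimension $3p-1$. The roles of $A$ and $B$ are exchanged here, for the following reason.

\begin{lemma}\label{swap}
In the $G$-equivariant derived category of $B$ we have
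$$\cH_B\simeq\cO_B\otimes R_{\cO}(A)[g]\,.$$
\end{lemma}
\begin{proof}
Let $e:\mathrm{Spec}\,k\to B$ be the origin. The automorphism $(y,y')\mapsto(y,y'-y)$ of $B\times B$ commutes with the diagonal action of $G$ and carries $\Delta$ to $\mathrm{id}\times e$. Hence $\cH_B\simeq\cO_B\otimes Le^{\ast}e_{\ast}k$.

The normalized Poincar\'e bundle $\mathcal{P}$ on $A\times B$ is canonically $G$-linearized. Its derived direct image to $B$ is $e_{\ast}k[-g]$ by \cite[\S13]{Mumford}, and this holds equivariantly because $G$ has no non-trivial character. The restriction of $\mathcal{P}$ to $A\times\{0\}$ is $\cO_A$. Base change along $e$ now gives $Le^{\ast}e_{\ast}k[-g]\simeq R_{\cO}(A)$.
\end{proof}

\begin{theorem}\label{HKR}
The complex $\cH_Y$ is formal, and
$$hh(X)=hh(Y)=h(Y)<h(X)\,.$$
Thus the HKR spectral sequence degenerates for $Y$ and does not degenerate for $X$.
\end{theorem}
\begin{proof}
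The formation of $\cH$ commutes with \'etale pullback and with products. So, under the equivalence between the derived category of $Y$ and the $G$-equivariant derived category of $B\times\tZ$, the complex $\cH_Y$ corresponds to $\cH_B\boxtimes\cH_{\tZ}$. The first factor is equivariantly formal by lemma~\ref{swap} and proposition~\ref{formal}~b). The second factor is the pullback of $\cH_Z$, which is formal by proposition~\ref{dimp}. Hence $\cH_Y$ is formal and $hh(Y)=h(Y)$. We have $hh(X)=hh(Y)$ by derived invariance.

By lemma~\ref{formulas}, proposition~\ref{formal}~b) and remark~\ref{same}, we have $h(X)=N$. Writing $D_i=\RG(\tZ,\Omega^i_{\tZ})$, we also have
$$ h(Y)=\sum_{i,j}w_{D_i}\bigl(R_{\cO}(B)\otimes{\textstyle\bigwedge^j}I_k\bigr)\,,\qquad N=\sum_{i,j}w_{D_i}\bigl(H^{\ast}(B,\cO_B)\otimes{\textstyle\bigwedge^j}I_k\bigr)\,.$$
By lemma~\ref{count}, each term of the first sum is at most the corresponding term of the second. By (\ref{selfdual}), the module $\bigwedge^{p-1}I_k$ is dual to $\bigwedge^pI_k\simeq H^p(B,\cO_B)$. Since $E$ is ordinary, proposition~\ref{drop}~b) applies to $R_{\cO}$ and shows that the inequality is strict for $(i,j)=(0,p-1)$. Therefore $h(Y)<N$.
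\end{proof}

Theorem~\ref{M2} follows by remark~\ref{numerical}. In characteristic $2$ we obtain a pair of fivefolds.

\section{Complex varieties}
In this section we carry out definition~\ref{XY} over $\CC$, with $d=2p-1$ and with any elliptic curve $E$.

\begin{theorem}\label{complex}
The derived equivalent varieties $X$ and $Y$ have the same Betti numbers, and
$$\sum_i\dim H^i(Y,\FF_p)<\sum_i\dim H^i(X,\FF_p)\,.$$
In particular, the $p$-primary torsion subgroups of $\bigoplus_iH^i(X,\ZZ)$ and $\bigoplus_iH^i(Y,\ZZ)$ are not isomorphic.
\end{theorem}
\begin{proof}
The composite $I\subset L\to I^{\vee}$ induces an equivariant isogeny $A\to B$. So the resulting map $X\to Y$ is an isomorphism on rational cohomology.

By descent and the K\"unneth formula, the two sums in the statement are $w_{\sing}(R_{\sing}(B))$ and $w_{\sing}(R_{\sing}(A))$. The second one equals $w_{\sing}(\Lambda\otimes\Lambda)$, by proposition~\ref{formal}~a) and remark~\ref{same}. The first one is strictly smaller, by remark~\ref{frob} and proposition~\ref{drop}~a). The last assertion follows from the universal coefficient theorem.
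\end{proof}

\begin{remark}
Ungraded cohomology with coefficients in $\FF_p$ is functorial for integral correspondences of arbitrary degree. Hence the integral Chow motives of $X$ and $Y$ remain non-isomorphic in the orbit category modulo Tate twists.
\end{remark}

\appendix

\section{The Hochschild complex in dimension $p$}
Antieau and Vezzosi \cite{AV} used self-duality to prove HKR degeneration in dimension $p$. We need the following version of their argument at the level of complexes of sheaves.

\begin{proposition}\label{dimp}
If $Z$ is a variety of dimension $p$ over $k$, then $\cH_Z$ is formal.
\end{proposition}
\begin{proof}
Represent $\cH_Z$ by the complex of sheaves of continuous Hochschild chains, as in \cite{Yekutieli}. The formula
$$a_0\otimes\cdots\otimes a_i\longmapsto\tfrac{1}{i!}\,a_0\,da_1\wedge\cdots\wedge da_i\qquad(i<p)$$
defines an $\cO_Z$-linear morphism $\pi:\cH_Z\to\bigoplus_{i<p}\Omega^i_Z[i]$, which is an isomorphism on homology sheaves in degrees $<p$.

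The composite $\cO_Z=L\Delta^{\ast}\cO_{Z\times Z}\to\cH_Z\to\cO_Z$ is the identity. So $\cO_Z$ is a direct summand of the perfect complex $\cH_Z$, and hence of its dual $\cH_Z^{\vee}$. The normal bundle of $\Delta$ is the tangent bundle, so $(\Delta_{\ast}\cO_Z)^{\vee}\simeq\Delta_{\ast}(\Omega^p_Z)^{-1}[-p]$. Applying $L\Delta^{\ast}$ we get
$$\cH_Z^{\vee}\simeq\cH_Z\otimes(\Omega^p_Z)^{-1}[-p]\,.$$
Therefore $\Omega^p_Z[p]$ is a direct summand of $\cH_Z$. A projection $r:\cH_Z\to\Omega^p_Z[p]$ induces on $p$th homology sheaves a surjection of line bundles, which must be an isomorphism. So $(\pi,r)$ is a quasi-isomorphism from $\cH_Z$ to $\bigoplus_{i\leq p}\Omega^i_Z[i]$.
\end{proof}

\end{document}
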